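# KPZ upper bounds for continuum directed polymers in all dimensions and for the critical two-dimensional stochastic heat flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a Brownian directed polymer in a Gaussian environment that is white in time and is smooth, with finite range, in space. In every dimension and at every temperature, we prove that the free energy at time $T$ fluctuates by $O(T^{1/3})$ and that the path wanders by $O(T^{2/3})$, with tail exponents $3/2$ and $3$. Thus the fluctuation and wandering exponents never exceed the one-dimensional KPZ values $1/3$ and $2/3$. In dimensions two and higher, the known bounds were $1/2$ and $3/4$. We obtain the same bounds on the exponents for the critical $(2+1)$-dimensional continuum polymer, whose partition functions are the critical 2d stochastic heat flow. The proofs rest on the fact that two polymers in a common environment tend to become exchangeable whenever they come close to each other.

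## 1 Introduction

For directed polymers, spatial dimension two is the borderline between relevant and irrelevant disorder. Any fixed amount of disorder eventually dominates the path, and a logarithmically weak coupling produces a nontrivial continuum model. Clark [Cl] constructed a hierarchical version of this model on a diamond fractal, as a guide to the Euclidean case, and left its behavior at large disorder parameter open.

The Euclidean model now exists. Its partition functions are the critical 2d stochastic heat flow (SHF) of Caravenna, Sun, and Zygouras [CSZ], its path measures were built in [CM], and its logarithm was defined in [B+]. At strong disorder, the recent works [BCT, BN, BTZ] concern the leading-order decay of the partition function. Our subject is the next term, namely the size of the fluctuations.

A polymer of length $T$ is expected to have free energy fluctuations of order $T^{\chi}$ and transversal displacements of order $T^{\xi}$. In dimension $d=1$ the predicted values are $\chi=1/3$ and $\xi=2/3$ [KPZ]. They have been verified for models with explicit stationary measures; see for instance [BQS, Se]. For $d=2$, simulations suggest $\chi\approx0.24$ and $\xi\approx0.62$ [PP].

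The rigorous upper bounds for $d\ge2$ are much weaker. Concentration inequalities give $\chi\le1/2$ [RT], with logarithmic improvements on the lattice [AZ], and this leads to $\xi\le3/4$ [Me, La]. We know of no better published bounds on the exponents at strong disorder.

In this article we prove that
$$\chi\le\tfrac13\qquad\text{and}\qquad\xi\le\tfrac23$$
for the Brownian polymer in every dimension (Theorem 2.1) and for the critical continuum polymer in dimension $2+1$ (Theorem 2.4). We prove no lower bounds, and lattice models are not covered.

The mechanism is as follows. Let $h(x)$ be the free energy of the polymer started at $x$, and let $V$ be the spatial covariance of the environment. Gaussian interpolation gives
$$\nabla_x\operatorname{Cov}\big(h(x),h(0)\big)=\beta^2\,\mathbb E\int_0^T\big\langle\nabla V(B_s-B'_s)\big\rangle\,ds,\tag{1.1}$$
where $B$ and $B'$ are sampled from the polymers started at $x$ and $0$ in the *same* environment. The paths may stay together for a time of order $T$. However, $\nabla V$ is odd, so only the antisymmetric part of the joint law of $(B_s,B_s')$ contributes. That part has mass at most $2$, and it loses mass at a definite rate while the paths are close. Hence (1.1) is bounded uniformly in $x$ and $T$. No ordering of paths is used, so the dimension plays no role.

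For the SHF, the term $\nabla V$ is singular. We replace (1.1) by an argument with finite translations, which sees the environment only through moments of partition functions.

Several ingredients come from earlier work. In one dimension, Gaussian integration by parts was combined with the exchange symmetry of two polymers by Gu and Quastel [GQ], and it is used to relate height covariances to coalescence in [GQX, RSZZ]. Bounding the variance and the displacement in terms of each other goes back to [CG, BQS]. We control negative moments of the SHF through Chen's Gaussian convexity theorem [Ch], following an observation of Liu and Xie [LX].

### 1.1 Notation and article organization

**Notation:** The heat kernel and semigroup of standard Brownian motion in $\mathbb R^d$ are $p_t$ and $P_t$. We use $\mathrm P_x,\mathrm E_x$ for Brownian motion started at $x$, and $\mathbb P,\mathbb E,\|\cdot\|_k$ for the environment. For measures $f,g$, a kernel $K$, and a function $q$, we write
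$$fq:=\int q\,df,\qquad fKq:=\iint f(dx)K(x,y)q(y)\,dy,\qquad f\wedge g:=f\otimes g-g\otimes f.$$
The constants $c,C$ may change from line to line.

**Organization:**

- Section 2 defines the models and states the two theorems.
- Section 3 proves the estimate on pairs of polymers that underlies both.
- Section 4 proves Theorem 2.1.
- Section 5 develops the argument with finite translations.
- Section 6 proves Theorem 2.4.

## 2 The models and the main results

### 2.1 The Brownian polymer

Fix $d\ge1$, $\beta>0$, and $\phi\in C_c^\infty(\mathbb R^d)$. Put $V(x):=\int\phi(y)\phi(x+y)dy$, which is even, and let $W$ be a space-time white noise. We switch the disorder on during a set of times $\mathcal O\subset[0,\infty)$ that is a finite union of bounded intervals. For a continuous path $B$, define
$$H_{s,t}(B):=\beta\int_{[s,t]\cap\mathcal O}\int_{\mathbb R^d}\phi(B_u-y)\,W(du,dy)-\frac{\beta^2}{2}V(0)\,\big|[s,t]\cap\mathcal O\big|$$
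and $H:=H_{0,\infty}$. The *free energy* and the *polymer measure* are
$$h(x):=\log\mathrm E_x\big[e^{H(B)}\big],\qquad\mu^x(dB):=e^{H(B)-h(x)}\,\mathrm P_x(dB).$$

When $\mathcal O=[0,T]$, we write $h_T$ and $\mu^x_T$. Up to an additive constant, the field $h_T$ has the law of the time-$T$ solution of the $d$-dimensional KPZ equation with smooth noise and flat initial data. By Jensen's inequality, $\mathbb E[h_T(0)]$ is nonpositive and superadditive, so $\lambda:=\lim_{T\to\infty}\mathbb E[h_T(0)]/T$ exists.

**Theorem 2.1.** *There are $c,C>0$, depending only on $d,\beta,\phi$, such that the following statements hold for all $T\ge1$.*

*(i) For $x,y\in\mathbb R^d$ and $|t|\le1$,*
$$\mathbb E\big[e^{t(h_T(x)-h_T(y))}\big]\le e^{Ct^2|x-y|}.$$

*(ii) For every unit vector $e$ and all $u,r>0$,*
$$\mathbb E\big[\mu^0_T(e\cdot B_u\ge r)\big]\le\exp\Big\{-c\min\Big(\frac{r^3}{u^2},\frac{r^2}{u}\Big)\Big\}.$$
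*In particular, $\mathbb E\int|B_T|^2d\mu_T^0\le CT^{4/3}$.*

*(iii) For $|t|\le1/2$,*
$$\mathbb E\big[e^{t(h_T(0)-\lambda T)}\big]\le Ce^{C|t|^3T}.$$
*In particular, $\operatorname{Var}(h_T(0))\le CT^{2/3}$ and $0\le\lambda T-\mathbb E[h_T(0)]\le CT^{1/3}$.*

**Remark 2.2.** Part (i) bounds the roughness exponent of the KPZ surface by $1/2$. Part (iii) gives
$$\mathbb P\big[|h_T(0)-\lambda T|\ge xT^{1/3}\big]\le Ce^{-cx^{3/2}}\qquad\text{for }0\le x\le T^{2/3}.$$

**Remark 2.3.** With $\mathbb E\mu^0_T$-probability tending to one, the whole path stays within distance $CT^{2/3}(\log T)^{1/3}$ of the origin. To see this, apply (ii) at integer times. The event $A$ that the path oscillates by $T^{2/3}$ within some unit time interval satisfies
$$\mathbb E[\mu_T^0(A)]\le\big(\mathrm P_0(A)\,\mathbb E[e^{-h_T(0)}]\big)^{1/2}\le Ce^{CT-cT^{4/3}}.$$

### 2.2 The critical continuum polymer

The point-to-point partition function is
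$$Z_{s,t}(x,y):=p_{t-s}(y-x)\,\kappa_{s,t}(x,y),$$
where $\kappa_{s,t}(x,y)$ is the average of $e^{H_{s,t}}$ over the Brownian bridge from $(s,x)$ to $(t,y)$.

Let $d=2$ and fix a smooth, radial, compactly supported probability density $\phi_1$. Take
$$\phi=\varepsilon^{-2}\phi_1(\cdot/\varepsilon),\qquad\beta^2=\frac{2\pi}{|\log\varepsilon|}+\frac{\pi(\vartheta+c_{\phi_1})}{|\log\varepsilon|^2},\tag{2.1}$$
where $\vartheta\in\mathbb R$ and $c_{\phi_1}$ is a normalizing constant. With the disorder on throughout $[s,t]$, the measures $Z_{s,t}(x,y)dxdy$ converge vaguely in law as $\varepsilon\to0$ to the SHF $\mathscr Z^\vartheta_{s,t}(dx,dy)$ [Ts]. Dilating time by $a$ and space by $\sqrt a$ changes $\vartheta$ to $\vartheta-\log a$ [CSZ].

The critical polymer must be started from a diffuse distribution, which we take to be Gaussian. Define
$$\nu^\vartheta_{\varsigma,T}(dy):=\int_{x\in\mathbb R^2}p_\varsigma(x)\,\mathscr Z^\vartheta_{0,T}(dx,dy).$$
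The total mass of this measure is the partition function, and its normalization is the law of the endpoint.

**Theorem 2.4.** *Fix $\vartheta\in\mathbb R$. As $T\to\infty$, uniformly over $\varsigma\in[1,T]$,*
$$\operatorname{Var}\big(\log\nu^\vartheta_{\varsigma,T}(\mathbb R^2)\big)\le T^{\frac23+o(1)}\qquad\text{and}\qquad\mathbb E\Bigg[\frac{\int|y|^2\,\nu^\vartheta_{\varsigma,T}(dy)}{\nu^\vartheta_{\varsigma,T}(\mathbb R^2)}\Bigg]\le T^{\frac43+o(1)}.$$

**Remark 2.5.** By scaling, the theorem also describes the limit $\vartheta\to\infty$, which corresponds to the regime $r\gg1$ of [Cl]. The standard deviation of $\log\nu^\vartheta_{1,1}(\mathbb R^2)$ is at most $e^{\vartheta/3+o(\vartheta)}$, and the root mean square displacement is at most $e^{\vartheta/6+o(\vartheta)}$.

## 3 Two polymers in a common environment

### 3.1 Preliminary facts

For any deterministic continuous path $a$, the process $B\mapsto H(B+a)$ has the same law as $H$. We call this *shear invariance*. It implies that the law of $\kappa_{s,t}(x,y)$ does not depend on $(x,y)$. For $k\ge1$, set
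$$\Lambda_k(s,t):=\max\big(\|\kappa_{s,t}\|_k,\|\kappa_{s,t}^{-1}\|_k\big)\ge1.$$

**Remark 3.1.** Let $\zeta$ be an average of positive random variables $X_i$ against a probability measure that is independent of them. By Jensen's inequality, $\|\zeta^{\pm1}\|_k\le\sup_i\|X_i^{\pm1}\|_k$, also conditionally on the measure. In particular,
$$\Lambda_k(r,t)\le\Lambda_k(r,s)\Lambda_k(s,t)\qquad\text{and}\qquad\Lambda_k(s,t)\le e^{(k+1)\beta^2V(0)(t-s)/2}.\tag{3.1}$$

**Remark 3.2.** We use the standard Gaussian interpolation formula in the following form. Let $X(\gamma)$ and $Y(\gamma')$ be jointly Gaussian processes with bounded means and variances. Suppose that their separate laws are fixed, while their cross-covariance $c_r(\gamma,\gamma')$ has a bounded continuous derivative in a parameter $r$. Put $U_i=\int e^X dm_i$ and $U'_j=\int e^Ydm_j'$ for finitely many finite measures $m_i,m_j'$. Then
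$$\frac d{dr}\mathbb E\big[\Phi(U,U')\big]=\sum_{i,j}\mathbb E\Big[\partial_{U_i}\partial_{U'_j}\Phi\iint e^{X(\gamma)+Y(\gamma')}\,\partial_rc_r\,dm_i\,dm_j'\Big],\tag{3.2}$$
provided that $\Phi$ and its derivatives grow at most polynomially in the variables and their reciprocals. This follows from the finite-dimensional formula by replacing $m_i,m'_j$ with empirical measures.

### 3.2 The asymmetry of a pair and its dissipation

*Boundary data* on $[t_0,t_1]$ consist of two measures $f,g$ and a positive function $q$, independent of the noise in $[t_0,t_1]$, such that $fP_{t_1-t_0}q$ and $gP_{t_1-t_0}q$ lie in $(0,\infty)$. For $s\in[t_0,t_1]$, put
$$f_s:=fZ_{t_0,s},\qquad g_s:=gZ_{t_0,s},\qquad q_s:=Z_{s,t_1}q.$$
These define boundary data on every subinterval. The partition functions $Z_f:=f_sq_s$ and $Z_g:=g_sq_s$ do not depend on $s$. The two polymers have time-$s$ marginals $q_s\,df_s/Z_f$ and $q_s\,dg_s/Z_g$, and we define their *asymmetry* by
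$$N_s:=\frac1{Z_fZ_g}\iint q_s(z)q_s(z')\,|f_s\wedge g_s|(dz,dz')\ \in[0,2].$$

**Lemma 3.3.** *(i) With $K=Z_{t_0,t_1}$,*
$$Z_fZ_g\,(N_{t_0}-N_{t_1})\ge\iint|f\wedge g|(dx,dx')\iint\min\big\{K(x,y)K(x',y'),K(x',y)K(x,y')\big\}\,q(y)q(y')\,dy\,dy'.$$
*In particular, $N_s$ is nonincreasing.*

*(ii) For the pair of polymers $\mu^{re},\mu^0$, where $r>0$ and $|e|=1$,*
$$N_0-N_u\le4\mu^{re}(e\cdot B_u\le r/2)+4\mu^0(e\cdot B_u\ge r/2).$$

*Proof.* Let $S$ denote the minimum in (i). It is symmetric in $(x,x')$, so it integrates to zero against $f\wedge g$. Therefore
$$|f_{t_1}\wedge g_{t_1}|\le|f\wedge g|\,(K\otimes K-S).$$
Integrating against $q\otimes q$ gives (i).

For (ii), test the antisymmetrized law of $(B_u,B'_u)$ against the sign of $e\cdot(B_u-B_u')$. This gives $N_u\ge2-4\,\mu^{re}\otimes\mu^0(e\cdot B_u\le e\cdot B_u')$. ∎

The next proposition says that the part of the asymmetry carried by nearby paths is dissipated.

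Let $t_0\le s\le s'\le t_1$ and $\ell:=t_1-t_0$. Let $X$ be the difference of two independent Brownian bridges on $[t_0,t_1]$, with $X_{t_0}=a$ and $X_{t_1}=b$. Suppose that a function $\psi\ge0$ satisfies
$$\mathrm E\big[\psi(X_s,X_{s'})\big]\le C_0\exp\Big\{-\frac{|a+b|^2}{6\ell}+\frac{|a-b|^2}{12\ell}\Big\}\qquad\text{for all }a,b.\tag{3.3}$$
With $p=p_{s'-s}$ and $P=P_{s'-s}$, interpreted as the identity if $s=s'$, define
$$\mathcal C:=\frac{\iint|f_s\wedge g_s|(dz,dz')\iint p(y-z)p(y'-z')\,\psi(z-z',y-y')\,q_{s'}(y)q_{s'}(y')\,dy\,dy'}{(f_sPq_{s'})\,(g_sPq_{s'})}.\tag{3.4}$$

**Proposition 3.4.** *Let $|t|\le1$, $w:=(Z_f/Z_g)^t$, and $\Lambda:=\Lambda_8(t_0,s)\Lambda_8(s,s')\Lambda_8(s',t_1)$. There is a constant $C=C(d,\ell,C_0)$ such that*
$$\mathbb E[w\,\mathcal C]\le C\Lambda^{12}\,\mathbb E\big[w\,(N_{t_0}-N_{t_1})\big].$$

*Proof.* Condition on the boundary data. Multiplying $f$ or $g$ by a constant multiplies both sides by the same factor, so we may assume that $fP_\ell q=gP_\ell q=1$. Write $a=x-x'$ and $b=y-y'$, and let $\Psi(a,b)$ be the left side of (3.3).

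**(a) Removing the disorder.** Use the bound $|f_s\wedge g_s|\le|f\wedge g|(Z_{t_0,s}\otimes Z_{t_0,s})$ and expand $q_{s'}=Z_{s',t_1}q$. The resulting integrand for $w\,\mathcal C$ has eight random factors: four kernels $\kappa$, the reciprocals of the two factors in the denominator of (3.4), $Z_f^t$, and $Z_g^{-t}$. By Remark 3.1, each has $L^8$ norm at most $\Lambda$. Hölder's inequality gives
$$\mathbb E[w\,\mathcal C]\le\Lambda^8\iint|f\wedge g|(dx,dx')\,A(x,x'),$$
where
$$A(x,x'):=\iint p_\ell(y-x)p_\ell(y'-x')\,\Psi(a,b)\,q(y)q(y')\,dy\,dy'.$$

In Lemma 3.3(i), the minimum is at least the corresponding minimum of heat kernels times the corresponding minimum of products of $\kappa=\kappa_{t_0,t_1}$. The variable
$$Y:=\min\{\kappa(x,y)\kappa(x',y'),\kappa(x',y)\kappa(x,y')\}\,Z_f^{t-1}Z_g^{-t-1}$$
satisfies $\mathbb E[Y]\ge1/\mathbb E[Y^{-1}]\ge1/(2\Lambda^4)$. Hence
$$\mathbb E\big[w(N_{t_0}-N_{t_1})\big]\ge\frac1{2\Lambda^4}\iint|f\wedge g|(dx,dx')\,D(x,x'),$$
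where
$$D(x,x'):=\iint\min\big\{p_\ell(y-x)p_\ell(y'-x'),\,p_\ell(y-x')p_\ell(y'-x)\big\}\,q(y)q(y')\,dy\,dy'.$$

**(b) A Gaussian inequality.** It remains to show that $A\le CD$ for an arbitrary $q$. Put $\bar x=(x+x')/2$ and $m(dy)=e^{-|y-\bar x|^2/2\ell}q(y)dy$. Then
$$p_\ell(y-x)p_\ell(y'-x')\,q(y)q(y')\,dy\,dy'=G\,e^{a\cdot b/2\ell}\,m(dy)m(dy'),\qquad G:=\frac{e^{-|a|^2/4\ell}}{(2\pi\ell)^d}.$$
By (3.3), we have $\Psi(a,b)e^{a\cdot b/2\ell}\le C_0e^{-(|a|^2+|b|^2)/12\ell}$. Thus
$$A\le C_0Ge^{-|a|^2/12\ell}\iint e^{-|b|^2/12\ell}\,dm\,dm\qquad\text{and}\qquad D=G\iint e^{-|a\cdot b|/2\ell}\,dm\,dm.$$

Tile $\mathbb R^d$ by cubes $Q$ of side $(1+|a|)^{-1}$. Keeping only the pairs $y,y'$ that lie in the same cube gives $D\ge cG\sum_Qm(Q)^2$. The inequality $2m(Q)m(Q')\le m(Q)^2+m(Q')^2$ gives
$$\iint e^{-|b|^2/12\ell}\,dm\,dm\le C(1+|a|)^d\sum_Qm(Q)^2.$$
Since $(1+|a|)^de^{-|a|^2/12\ell}$ is bounded, we get $A\le CD$. ∎

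## 4 Proof of Theorem 2.1

In this section $\mathcal O=[0,T]$. For a deterministic path $a$, put $F(a):=\log\mathrm E_0[e^{H(B+a)}]$. We use two kinds of paths.

- If $a\equiv x$, then $F(a)=h_T(x)$.
- If $a(s)=\theta\min(s,u)$ with $\theta\in\mathbb R^d$, then the Cameron–Martin formula gives
$$F(a)-F(0)=\log\int e^{\theta\cdot B_u}d\mu^0-\frac{|\theta|^2u}2.\tag{4.1}$$

**Lemma 4.1.** *There is a constant $C_1$ such that, for both kinds of paths and all $|t|\le1$,*
$$\mathbb E\big[e^{t(F(a)-F(0))}\big]\le\exp\big\{C_1t^2\sup_s|a(s)|\big\}.$$

*Proof.* Put $w_r:=e^{t(F(ra)-F(0))}$. The process $H(\cdot+ra)$ has a fixed law, and its cross-covariance with $H$ is $\beta^2\int_0^TV(B_s+ra(s)-B_s')ds$. By (3.2),
$$\frac d{dr}\mathbb E[w_r]=-t^2\beta^2\int_0^Ta(s)\cdot\mathbb E[w_rJ_s]\,ds.\tag{4.2}$$
Here $J_s$ is the average of $\nabla V(z-z')$ when $z$ and $z'$ are the time-$s$ positions of the polymers associated with $F(ra)$ and $F(0)$.

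Suppose that on $[s-1,s+1]$ these two polymers are described by boundary data $(f,g,q)$. Since $\nabla V$ is odd,
$$J_s=\frac1{2Z_fZ_g}\iint\nabla V(z-z')\,q_s(z)q_s(z')\,(f_s\wedge g_s)(dz,dz').$$
Hence $|J_s|\le C\,\mathcal C$, where $\mathcal C$ is defined by (3.4) with $s'=s$, $\ell=2$, and $\psi=e^{-|X_s|^2}$. The vector $X_s$ has mean $(a+b)/2$ and identity covariance in the notation of (3.3), so that condition holds with $C_0=1$. Proposition 3.4 and (3.1) give
$$\mathbb E\big[w_r|J_s|\big]\le C\,\mathbb E\big[w_r(N_{s-1}-N_{s+1})\big].\tag{4.3}$$

For $a\equiv x$, the boundary data $(\delta_{rx},\delta_0,1)$ on $[0,T+1]$ cover all $s\in[1,T]$. The right side of (4.3) telescopes, and we obtain
$$\Big|\frac d{dr}\mathbb E[w_r]\Big|\le Ct^2|x|\,\mathbb E[w_rY_r],\qquad Y_r:=N_0-N_{T+1}+\int_0^1|J_s|\,ds\le C.\tag{4.4}$$

For $a(s)=\theta\min(s,u)$, the two polymers differ only by the weight $e^{r\theta\cdot B_u}$. After time $u$ they have a common terminal function, so (4.3) applies for $s\ge u+1$. Before time $u$ they have a common initial condition, so the time reversal of (4.3) applies for $1<s\le u-1$. Each of these two ranges telescopes. The remaining times have total length at most $3$, and $J_s$ is bounded.

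In both cases, $|\frac d{dr}\mathbb E[w_r]|\le C_1t^2\sup_s|a(s)|\,\mathbb E[w_r]$. Integrate over $r\in[0,1]$. ∎

*Proof of Theorem 2.1.* Part (i) is Lemma 4.1 for constant paths, together with stationarity.

**Part (ii).** By Lemma 4.1 and (4.1), for $t\in(0,1]$,
$$\mathbb E\Big[\Big(\int e^{\theta\cdot B_u}d\mu^0_T\Big)^t\Big]\le\exp\Big\{\frac{t|\theta|^2u}2+C_1t^2|\theta|u\Big\}.\tag{4.5}$$
A probability is at most its own $t$-th power. Markov's inequality with $\theta=re/u$ therefore gives
$$\mathbb E\big[\mu_T^0(e\cdot B_u\ge r)\big]\le\exp\Big\{-\frac{tr^2}{2u}+C_1t^2r\Big\}.$$
Choose $t=\min(1,r/(4C_1u))$.

**Part (iii), random fluctuations.** Let $|t|\le1/2$, and take $a\equiv e$ in (4.4) for a unit vector $e$. Put $I(r):=\min(r^3/T^2,r^2/T)$.

By Lemma 3.3(ii), part (ii), and the compact support of $V$, we have $\mathbb E[Y_r]\le Ce^{-cI(r)}$. Also $\mathbb E[w_r]\ge1$ by Jensen's inequality, and $\mathbb E[w_r^2]\le e^{Ct^2r}$ by part (i). Applying Cauchy–Schwarz in (4.4) gives
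$$\frac d{dr}\log\mathbb E[w_r]\le Ct^2\min\big\{1,\,e^{Ct^2r-cI(r)}\big\}.$$

Let $C'\ge1$. For $r\ge C'(T^{2/3}+|t|T)$, we have $I(r)\ge C't^2r$. If $C'$ is large, the minimum above is then at most $e^{-cI(r)/2}$, whose integral is $O(T^{2/3})$. Hence, for every $r$,
$$\log\mathbb E[w_r]\le Ct^2(T^{2/3}+|t|T).$$

White noise is mixing under spatial translations, so $\mathbb E[w_r]\to\mathbb E[e^{th_T(0)}]\,\mathbb E[e^{-th_T(0)}]$ as $r\to\infty$. Write $m_T:=\mathbb E[h_T(0)]$. Jensen's inequality for the second factor yields
$$\mathbb E\big[e^{t(h_T(0)-m_T)}\big]\le\exp\big\{Ct^2T^{2/3}+C|t|^3T\big\}.\tag{4.6}$$

**Part (iii), the mean.** If $h'$ is an independent copy of $h_T$, then
$$m_{2T}-2m_T=\mathbb E\log\int e^{h'(B_T)-h'(0)}d\mu_T^0.$$
Put $t=T^{-1/3}$ and $S:=\sup_{z\in\mathbb Z^d}\{h'(z)-h'(0)-t|z|\}$. Round $B_T$ to a lattice point. The rounding error costs only a constant, by part (i) and Jensen's inequality in $h'$. Thus
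$$m_{2T}-2m_T\le C+\mathbb E[S]+\mathbb E\log\int e^{t|B_T|}d\mu_T^0.$$

We have $e^{t|x|}\le\sum_{\theta\in\{\pm t\}^d}e^{\theta\cdot x}$ and $\mathbb E\log\sum_\theta A_\theta\le t^{-1}\log\sum_\theta\mathbb E[A_\theta^t]$. By (4.5), the last term above is therefore at most $CT^{1/3}$.

Part (i) gives $\|h'(x)-h'(y)\|_{4d}\le C|x-y|^{1/2}$ for $|x-y|\ge1$. Dyadic chaining then gives, for $R\ge1$,
$$\Big\|\max_{z\in\mathbb Z^d,\,|z|\le R}|h'(z)-h'(0)|\Big\|_{4d}\le C\sum_{1\le2^j\le R}(R/2^j)^{1/4}\,2^{j/2}\le C\sqrt R.$$
The ball $|z|\le T^{2/3}$ thus contributes at most $CT^{1/3}$ to $\mathbb E[S]$. By the inequality $(X-b)_+\le X^4/b^3$, the shell $2^j\le|z|/T^{2/3}\le2^{j+1}$ contributes at most $C2^{-j}T^{1/3}$.

We conclude that $m_{2T}\le2m_T+CT^{1/3}$. Iterating gives $\lambda T-m_T\le CT^{1/3}$, and superadditivity gives $m_T\le\lambda T$. Together with (4.6), this proves (iii), because $|t|T^{1/3}+t^2T^{2/3}\le2(1+|t|^3T)$. ∎

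## 5 An argument with finite translations

The constants in Section 4 diverge in the limit (2.1). The next proposition depends on the microscopic model only through moments on unit time intervals. In it, $L$ is an integer that depends only on $d$ and is fixed in Section 5.3.

**Proposition 5.1.** *For each large $T$, suppose we are given $\beta$, $\phi$, and $\mathcal O$ such that $\mathcal O\subset[L,T]$ and $\phi\ge0$ is supported in the ball of radius $1/2$. Assume that for every $k$ there is a $C_k$ with*
$$\sup_{n\in\mathbb N_0}\Lambda_k(n,n+1)\le(\log T)^{C_k}\quad\text{for all large }T.\tag{5.1}$$
*Then $\operatorname{Var}(h(0))\le T^{2/3+o(1)}$.*

We also record a standard consequence of shear invariance, valid for all $\beta,\phi,\mathcal O$.

**Lemma 5.2.** *Let $\sigma^2:=\operatorname{Var}(h(0))$. For every unit vector $e$ and every $u>0$,*
$$\mathbb E\int(e\cdot B_u)^2d\mu^0\le8u(1+\sigma).$$

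*Proof.* The function $\log^2$ is concave on $[\exp(1),\infty)$. Hence, for $\theta>0$,
$$\theta\Big(\int(e\cdot B_u)^2d\mu^0\Big)^{1/2}\le1+\log\int e^{\theta|e\cdot B_u|}d\mu^0.$$
Apply (4.1) with $\pm\theta e$. Since $F(a)$ and $F(0)$ have the same law, the right side has $L^2$ norm at most $2+\theta^2u/2+4\sigma$. Optimize over $\theta$. ∎

For the rest of this section we assume the hypotheses of Proposition 5.1. Fix a small $\eta>0$ and a unit vector $e$, and put
$$M:=T^\eta,\qquad\delta:=e/M.$$
We call a random variable *negligible* if its $L^1$ norm is $O(T^{-A})$ for every $A$. We call an event *overwhelming* if the indicator of its complement is negligible.

We consider the pair of polymers started from $f_0=\delta_x$ and $g_0=\delta_0$, where $x\ne0$, with terminal function $q=1$. Put $q_n':=q_n(\cdot+\delta)$. All estimates below are uniform in $x$ and in the integers $n\le\lceil T\rceil$.

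### 5.1 Comparing $q_n$ with its translate

Let $\mathcal B_n$ be the set of $y$ for which $q'_n(y)/q_n(y)\notin[M^{-1},M]$. For $n\ge1$, let $\varrho_n$ be the largest of the ratios
$$\frac{\hat f(\hat q\,1_{\mathcal B_n})}{\hat f\hat q},\qquad\hat f\in\{f_n,\ g_n,\ f_{n-1}P_1,\ g_{n-1}P_1\},\quad\hat q\in\{q_n,q_n'\}.$$

**Lemma 5.3.** *The variable $\varrho_n$ is negligible. On the event $\varrho_n\le1/2$, each of the four measures $\hat f$ satisfies*
$$\hat f\min(q_n,q_n')\ge\frac{\hat fq_n}{2M},\qquad\hat fq_n'\le2M\,\hat fq_n,\qquad\hat f(q_n'1_{\mathcal B_n})\le2M\varrho_n\,\hat fq_n.\tag{5.2}$$

*Proof.* The inequalities (5.2) follow directly from the definitions.

**(a) A fixed point is unlikely to lie in $\mathcal B_n$.** Let $\mathfrak h:=\log q_n$ and, for an integer $r\ge1$, let $\mathfrak h_r:=\log P_rq_{n+r}$. By Remark 3.1 and (5.1),
$$\|\mathfrak h(y)-\mathfrak h_r(y)\|_k\le C_kr\log T\qquad\text{and}\qquad\|\mathfrak h(y)\|_k\le C_kT\log T.$$
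The function $\mathfrak h_r(y)+|y|^2/2r$ is convex. Therefore
$$\frac{\mathfrak h(re)-\mathfrak h(0)}r\le\frac{\mathfrak h(2re)-\mathfrak h(0)}{2r}+E_r,\qquad\|E_r\|_k\le C_k\log T.$$
Iterating over $r=1,2,4,\dots$ until $r\ge T$ gives $\|(\mathfrak h(e)-\mathfrak h(0))_+\|_k\le C_k\log^2T$.

Convexity with $r=1$ now gives $\|(\mathfrak h_1(\delta)-\mathfrak h_1(0))_+\|_k\le C_kM^{-1}\log^2T$. The negative part obeys the same bound, by stationarity and the same argument with $-e$. Finally, $e^{\pm(\mathfrak h-\mathfrak h_1)}$ has polylogarithmic moments by (5.1). Thus the event $y\notin\mathcal B_n$ is overwhelming, uniformly in $y$.

**(b) Integrating over the point.** Consider the probability density $\hat f(y)\hat q(y)/(\hat f\hat q)$. If the disorder in $[n-1,n+1]$ is removed, it becomes a mixture of Gaussian densities of variance $1/2$, so it is at most $1$. Restoring the disorder multiplies it by three factors to which Remark 3.1 applies. Its value at any $y$ therefore has polylogarithmic $L^2$ norm.

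By (a) and Cauchy–Schwarz, the mass that it gives to the part of $\mathcal B_n$ within distance $T^2$ of the starting point is negligible. The mass at larger distances is a ratio $X_1/X_2\le1$ with $\mathbb E[X_1]\le Ce^{-cT^3}$ and $\mathbb E[X_2^{-1}]\le e^{T\log T}$. Its mean is at most $(\mathbb E[X_1]\mathbb E[X_2^{-1}])^{1/2}$, so it is also negligible. ∎

### 5.2 A line integral

Let $f,g$ be finite measures on a space $S$, and let $U,U'$ be positive integrable functions. Put $m:=f+g$ and $\pi:=df/dm$, so that
$$(f\wedge g)(dz,dz')=(\pi(z)-\pi(z'))\,m(dz)m(dz').$$

We replace $U$ by $U'$ gradually, in order of increasing $\pi$, breaking ties with an auxiliary uniform variable. Precisely, order the points $(z,\upsilon)\in S\times[0,1]$ lexicographically by $(\pi(z),\upsilon)$. Let $S_v$ be the initial segment that carries a fraction $v$ of the mass of $m\otimes\mathrm{Leb}$. Define a curve in $(0,\infty)^2$ and an integral along it by
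$$\Gamma(v):=\int\big(U'1_{S_v}+U1_{S_v^c}\big)\,d(f,g)\,d\upsilon,\qquad\mathcal I(f,g;U,U'):=\int_\Gamma\log z_2\;d\log z_1.$$
Write $\underline f:=f\min(U,U')$ and $\overline f:=f(U+U')$, and similarly for $g$. For a function $\pi$ on $S$, write $\Delta\pi:=\pi(z)-\pi(z')$.

**Lemma 5.4.** *(i) We have $|\mathcal I|\le C\big(1+|\log\underline f|+|\log\overline f|+|\log\underline g|+|\log\overline g|\big)^2$.*

*(ii) If $\tilde{\mathcal I}$ is obtained by ordering with another function $\tilde\pi$ in place of $\pi$, then*
$$|\mathcal I-\tilde{\mathcal I}|\le\frac1{\underline f\,\underline g}\iint|U'-U|(z)\,|U'-U|(z')\,\big|\operatorname{sgn}\Delta\pi-\operatorname{sgn}\Delta\tilde\pi\big|\,|f\wedge g|(dz,dz').$$

*(iii) Suppose that $\pi$ takes finitely many values $\pi_1<\pi_2<\cdots$. Put $U_i:=\int_{\pi=\pi_i}U\,dm$ and $\bar U:=\sum_iU_i$, and similarly for $U'$. If $\alpha$ is a smooth one-form with $d\alpha=\omega\,dz_1\wedge dz_2$, then*
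$$\Big|\partial_{U_i}\partial_{U_j'}\int_\Gamma\alpha\Big|\le|\pi_i-\pi_j|\,\big(\|\omega\|_\infty+\|\nabla\omega\|_\infty(\bar U+\bar U')\big).$$

*Proof.* Part (i): The first coordinate $\Gamma_1$ is at least $\underline f$. It is the sum of an increasing and a decreasing function, each with values in $[0,\overline f]$. Hence
$$\int|d\log\Gamma_1|\le2\int_0^{\overline f}\frac{da}{\max(a,\underline f)}=2+2\log(\overline f/\underline f).$$
The second coordinate stays in $[\underline g,\overline g]$.

Part (ii): Consider first two polygons that traverse the same finite set of steps in different orders. One is turned into the other by adjacent transpositions, one for each inverted pair of steps. By Green's formula, each transposition changes the integral by at most the area of the corresponding parallelogram times the supremum of $1/(z_1z_2)$ on it.

In general, cut each of the two orders into $j$ pieces of equal mass, using independent tie-breaking variables. Take as steps the integrals of $(U'-U)\,d(f,g)$ over the $j^2$ intersections of pieces. All the parallelograms lie in the region $z_1\ge\underline f$, $z_2\ge\underline g$. The polygons for the two lexicographic orders of the intersections converge uniformly to the two curves, with bounded length. Let $j\to\infty$. A pair with $\Delta\pi\neq0$ is inverted with probability $\frac12|\operatorname{sgn}\Delta\pi-\operatorname{sgn}\Delta\tilde\pi|$, and pairs with $\Delta\pi=0$ span no area.

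Part (iii): Put $u_i:=(\pi_i,1-\pi_i)$, so that $u_i\wedge u_k=\pi_i-\pi_k$. The integral equals that along the polygon with vertices $\Gamma^k=\sum_{i\le k}U_i'u_i+\sum_{i>k}U_iu_i$. Increasing $U_i$ translates the part from $\Gamma^0$ to $\Gamma^{i-1}$ in the direction $u_i$. Thus
$$\partial_{U_i}\int_\Gamma\alpha=-\alpha(\Gamma^0)[u_i]+\int_{\Gamma^0}^{\Gamma^{i-1}}\omega\;u_i\wedge d\Gamma.$$
This does not depend on $U'_j$ for $j\ge i$. For $j<i$, its derivative in $U_j'$ is
$$\omega(\Gamma^j)\,u_i\wedge u_j+\int_{\Gamma^j}^{\Gamma^{i-1}}(u_j\cdot\nabla\omega)\;u_i\wedge d\Gamma.$$
Finally, $|u_i\wedge u_k|\le|\pi_i-\pi_j|$ for $j\le k\le i$. ∎

### 5.3 Proof of Proposition 5.1

Define $\mathcal I_n:=\mathcal I(f_n,g_n;q_n,q_n')$ and $\mathsf C(x):=\operatorname{Cov}(h(x),h(0))$. For $n\ge T$ we have $q_n=q_n'=1$, so $\mathcal I_n=0$. For $n=0$, the curve moves first in its second coordinate and then in its first. Therefore
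$$\mathbb E[\mathcal I_0]=\mathbb E\big[h(\delta)\big(h(x+\delta)-h(x)\big)\big]=\mathsf C(x)-\mathsf C(x-\delta).\tag{5.3}$$

We compare $\mathcal I_n$ with $\mathcal I_{n+1}$. Write $K:=Z_{n,n+1}$, $q:=q_{n+1}$, $q':=q'_{n+1}$, and $K^\delta(z,y):=K(z+\delta,y+\delta)$. Then
$$\mathcal I_n=\mathcal I(f_n,g_n;Kq,K^\delta q'),\qquad\text{and we put}\qquad\mathcal I_n^*:=\mathcal I(f_n,g_n;Kq,Kq').$$

By Jensen's inequality and Remark 3.1, the logarithms in Lemma 5.4(i) have $L^k$ norms $O(T\log T)$. So $\mathcal I_n$ and $\mathcal I_n^*$ have polynomially bounded $L^2$ norms. Up to negligible errors, we may therefore use (5.2) at time $n+1$. For $\hat f=f_nP_1$ and $\hat f=g_nP_1$, the event that the corresponding ratios are at most $1/2$ does not involve the noise in $[n,n+1]$.

**(a) From $\mathcal I_n^*$ to $\mathcal I_{n+1}$.** Let $\pi_n:=df_n/d(f_n+g_n)$. Consider the space of pairs $(z,y)$, with the measures $f_n(dz)K(z,y)dy$ and $g_n(dz)K(z,y)dy$ and the functions $q(y)$ and $q'(y)$. Ordering by $\pi_n(z)$ produces $\mathcal I_n^*$. Ordering by $\pi_{n+1}(y)$ produces $\mathcal I_{n+1}$.

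Since $f_n\wedge g_n$ has the sign of $\Delta\pi_n$,
$$|f_n\wedge g_n|\,\big|\operatorname{sgn}\Delta\pi_n-\operatorname{sgn}\Delta\pi_{n+1}\big|=(f_n\wedge g_n)\,\big(\operatorname{sgn}\Delta\pi_n-\operatorname{sgn}\Delta\pi_{n+1}\big).$$
The integral of the right side against $K(z,y)K(z',y')q(y)q(y')$ equals $Z_fZ_g(N_n-N_{n+1})$. Also $|q'-q|\le Mq+q'1_{\mathcal B_{n+1}}$. Lemma 5.4(ii) and (5.2) give
$$|\mathcal I_n^*-\mathcal I_{n+1}|\le CM^4(N_n-N_{n+1})+\text{negligible}.\tag{5.4}$$

**(b) From $\mathcal I_n$ to $\mathcal I_n^*$.** If $n<L$, then $K=K^\delta=P_1$ and there is nothing to prove. Otherwise, condition on the noise outside $[n,n+1]$, and assume that (5.2) holds for $f_nP_1$ and $g_nP_1$.

Let $K''$ be an independent copy of $K$. We compare each choice $K'\in\{K,K^\delta\}$ with the choice $K'=K''$ in the expression $\mathcal I(f_n,g_n;U,U')$, where $U=Kq$ and $U'=K'q'$.

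Normalize $f_n$ and $g_n$ so that $f_nP_1q=g_nP_1q=1$. This changes $\mathcal I$ by a constant multiple of $\log f_nU'-\log f_nU$, whose mean is the same for all three choices of $K'$. By (5.1) and (5.2), the variables
$$\bar U:=(f_n+g_n)U\qquad\text{and}\qquad\bar U':=(f_n+g_n)U'$$
have $L^k$ norms at most $4M(\log T)^{C_k}$. Moreover, each coordinate of the curve is at least $\zeta/2M$, where $\zeta$ is an average of minima of two kernels $\kappa$. With overwhelming probability, both coordinates therefore stay above $M^{-2}$.

Choose a smooth function $\operatorname{lg}$ that agrees with $\log$ on $[M^{-2},\infty)$ and satisfies $|\operatorname{lg}'|\le CM^2$ and $|\operatorname{lg}''|\le CM^4$. At a negligible cost, we replace $\mathcal I$ by $\int_\Gamma\alpha$ with $\alpha=\operatorname{lg}z_2\,d\operatorname{lg}z_1$. For this form, $|\omega|+|\nabla\omega|\le CM^6$.

Suppose first that $\pi$ takes finitely many values, and define
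$$\mathcal J:=3M^2\sum_{i,j}|\pi_i-\pi_j|\,U_iU_j'+\tfrac12(\bar U-M^2)_+^2\,\bar U'+\tfrac12\bar U\,(\bar U'-M^2)_+^2.$$
Then $\partial_{U_i}\partial_{U_j'}\mathcal J\ge|\pi_i-\pi_j|(1+\bar U+\bar U')$. By Lemma 5.4(iii), both functions $CM^6\mathcal J\pm\int_\Gamma\alpha$ have nonnegative mixed derivatives.

Let $W'$ and $W''$ be the noises that define $K'$ and $K''$, and interpolate through $rW'+\sqrt{1-r^2}\,W''$. Because $V\ge0$, the cross-covariance with the Hamiltonian of $K$ increases with $r$. Hence (3.2) gives
$$\Big|\mathbb E_{K'}\int_\Gamma\alpha-\mathbb E_{K''}\int_\Gamma\alpha\Big|\le CM^6\big(\mathbb E_{K'}[\mathcal J]-\mathbb E_{K''}[\mathcal J]\big).$$
The last two terms of $\mathcal J$ are negligible. Up to a negligible error, the right side is therefore
$$CM^8\iint|f_n\wedge g_n|(dz,dz')\iint\operatorname{Cov}\big(K(z,y),K'(z',y')\big)\,q(y)q'(y')\,dy\,dy'.\tag{5.5}$$
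For a general $\pi$, replace it by $\lfloor j\pi\rfloor/j$, keeping $m$ fixed, and let $j\to\infty$. The curves converge uniformly with bounded length, so the same bound holds.

**(c) The covariance.** Let
$$\mathsf d:=\min_{s\in[0,1]}\big|(1-s)(z-z')+s(y-y')\big|.$$
Let $A$ be the event that a bridge deviates from its chord by at least $(\mathsf d-2)/2$. Two bridges outside $A$ see independent environments, even after a translation by $\delta$. The contribution $\kappa(A)$ of the event $A$ to $\kappa$ satisfies
$$\|\kappa(A)\|_2\le\|\kappa(A)\|_1^{1/3}\|\kappa\|_4^{2/3}\le Ce^{-c_0\mathsf d^2}\Lambda_4(n,n+1),$$
where $c_0\in(0,1/2]$ depends only on $d$. By Cauchy–Schwarz, the covariance in (5.5) is at most
$$(\log T)^C\,p_1(y-z)p_1(y'-z')\,e^{-c_0\mathsf d^2}.$$

Use $q'\le Mq+q'1_{\mathcal B_{n+1}}$ and (5.2), and then remove the conditioning. This gives
$$\big|\mathbb E[\mathcal I_n-\mathcal I_n^*]\big|\le M^{10}\,\mathbb E[\mathcal C]+\text{negligible},\tag{5.6}$$
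where $\mathcal C$ is (3.4) with $s=n$, $s'=n+1$, and $\psi=e^{-c_0\mathsf d^2}$.

We now fix $L$ so that $\ell:=2L+1\ge4/c_0$, and verify (3.3) on the interval $[n-L,n+1+L]$. The Gaussian vectors $Y=(X_n+X_{n+1})/2$ and $Y'=X_{n+1}-X_n$ are independent. Their means are $(a+b)/2$ and $(b-a)/\ell$, and their coordinates have variances at most $\ell/2$ and $2$. Since $\mathsf d^2\ge|Y|^2/2-|Y'|^2/4$,
$$\mathrm E\big[e^{-c_0\mathsf d^2}\big]\le C\exp\Big\{-\frac{|a+b|^2}{4(\ell+2/c_0)}+\frac{|a-b|^2}{4\ell^2}\Big\}.$$
This implies (3.3). Proposition 3.4 with $t=0$ then gives
$$\mathbb E[\mathcal C]\le(\log T)^C\,\mathbb E[N_{n-L}-N_{n+1+L}].\tag{5.7}$$

**(d) Summation.** Put $u:=\lceil T\rceil+L$ and $x=j\delta$ with $j\ge1$. Sum (5.4), (5.6), and (5.7) over $n$, and use (5.3) and Lemma 3.3(ii). We get
$$\big|\mathsf C(j\delta)-\mathsf C((j-1)\delta)\big|\le M^{11}\,\mathbb E\Big[\mu^0\Big(|e\cdot B_u|\ge\frac j{2M}\Big)\Big]+\text{negligible}.\tag{5.8}$$

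Next, $\mathsf C(x)$ is negligible for $|x|\ge T^3$. Indeed, let
$$\tilde h(x):=\log\Big(e^{-T^2}+\mathrm E_x\big[e^H;\ \sup_{s\le T}|B_s-x|\le T^2\big]\Big).$$
Then $\tilde h(x)$ and $\tilde h(0)$ are independent. Since $\log^2(1+y)\le y$ for $y\ge0$,
$$\|h(x)-\tilde h(x)\|_2^2\le Ce^{T^2-cT^3}+e^{-T^2+T\log T}.$$

Sum (5.8) over $j\le\lceil MT^3\rceil$ and apply Lemma 5.2. With $\sigma^2=\mathsf C(0)$,
$$\sigma^2\le1+2M^{12}\,\mathbb E\int|e\cdot B_u|\,d\mu^0\le1+CM^{12}\sqrt{T(1+\sigma)}.$$
Thus $\sigma^2\le CT^{2/3+16\eta}$, and $\eta$ is arbitrary. ∎

## 6 Proof of Theorem 2.4

In the scaling (2.1), the moments of $\kappa_{n,n+1}$ diverge as $\varepsilon\to0$. We restore (5.1) by switching the disorder off for a polynomially short time around each integer. We then show that this changes the free energy by $O(1)$.

### 6.1 Known results

Besides the convergence and scaling stated in Section 2.2, we use the following three results.

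**(I) Moments** [GQT]. For $k\ge2$ and $t>0$, the operators with kernel $\mathbb E\prod_{i=1}^kZ_{0,t}(x_i,y_i)$ on $L^2(\mathbb R^{2k})$ converge in norm as $\varepsilon\to0$ to $\mathcal Q_t=e^{-t\mathcal H}$. The operator $\mathcal H$ is self-adjoint and bounded below. For large $E$,
$$(\mathcal H+E)^{-1}=\mathcal G+\sum_{\alpha,\alpha'}\mathcal GS_\alpha^*\,\mathcal M_{\alpha\alpha'}\,S_{\alpha'}\mathcal G,\qquad\mathcal G:=(E-\tfrac12\Delta)^{-1}.\tag{6.1}$$
Here $\alpha$ and $\alpha'$ range over pairs $\{i,j\}$, the operator $S_\alpha$ restricts a function to the subspace $x_i=x_j$, and each $\mathcal M_{\alpha\alpha'}$ is bounded on $L^2(\mathbb R^{2k-2})$. By uniform integrability, $\mathcal Q_t$ gives the $k$-th moments of the SHF.

**(II) Small balls** [LZ]. Let $\mathcal U_\rho$ be the uniform density on a ball of radius $\rho$. As $\rho\to0$, the $k$-th moment of $\int\mathcal U_\rho(x)\mathscr Z^\vartheta_{0,1}(dx,\mathbb R^2)$ is at most $(\log\frac1\rho)^{\binom k2+o(1)}$.

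**(III) Gaussian convexity** [Ch]. If $G$ is a convex Lipschitz function of a Gaussian vector, then $t\mapsto t^{-1}\log\mathbb E[e^{tG}]$ is convex on $\mathbb R$.

Apply (III) at the points $-k,1,2$ to the logarithm of an empirical approximation of $\kappa=\kappa_{s,t}(x,y)$, and use $\mathbb E[\kappa]=1$. In the limit, this gives
$$\mathbb E[\kappa^{-k}]\le\mathbb E[\kappa^2]^{k(k+1)/2}.\tag{6.2}$$

### 6.2 Switching the disorder off near integer times

**Lemma 6.1.** *For each $k\ge2$ there is a $C$ such that, for $\tau\le1/8$ and $t\in[1/4,1]$,*
$$\big\|\mathcal Q_t\,p_\tau^{\otimes k}\big\|_{H^{1/2}(\mathbb R^{2k})}\le C\big(\log\tfrac1\tau\big)^C.$$

*Proof.* By the trace theorem, $S_\alpha$ maps $H^{3/2}$ boundedly into $L^2$. So (6.1) gives $\langle v,(\mathcal H+E)^{-1}v\rangle\le C\|v\|^2_{H^{-1/2}}$. By duality,
$$\|v\|_{H^{1/2}}^2\le C\langle v,(\mathcal H+E)v\rangle.\tag{6.3}$$

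Let $v_t:=e^{-Et}\mathcal Q_tp_\tau^{\otimes k}\ge0$. Since $\mathcal Q_t\ge P_t$ as kernels, we have $\|v_t\|_{L^1}\le m:=\|\mathcal Q_1p_\tau^{\otimes k}\|_{L^1}$ for $t\le1$. The function $p_\tau$ is dominated by a combination of translates of $\mathcal U_{\sqrt\tau}$ whose coefficients have a bounded sum. Hence (II) and Minkowski's inequality give $m\le C(\log\frac1\tau)^C$.

We now follow Nash's argument [Na]. With $n=2k$, Nash's inequality reads
$$\|v\|_{L^2}^{n+1}\le C\|v\|_{H^{1/2}}^n\|v\|_{L^1}.$$
By (6.3), the function $y(t):=\|v_t\|_{L^2}^2$ satisfies $y'\le-c\,m^{-2/n}y^{1+1/n}$. Therefore $y(1/8)\le Cm^2$. The spectral theorem gives $\langle v_t,(\mathcal H+E)v_t\rangle\le Cm^2$ for $t\ge1/4$, and we apply (6.3) again. ∎

For $\varsigma\le T$ and $0\le\tau\le1/8$, let $h^{\varepsilon,\tau}$ denote the free energy $h(0)$ in the scaling (2.1) with
$$\mathcal O=[\varsigma,\varsigma+T]\setminus\bigcup_{n\in\mathbb Z}(n-\tau,n+\tau).$$

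**Lemma 6.2.** *For $\tau\in(0,1/8]$ and $T\ge1$, with constants that do not depend on $\tau,\varsigma,T$:*

*(i) $\displaystyle\limsup_{\varepsilon\to0}\ \sup_n\Lambda_k(n,n+1)\le C_k\big(\log\tfrac1\tau\big)^{C_k}$ for every $k$.*

*(ii) $\displaystyle\limsup_{\varepsilon\to0}\big\|h^{\varepsilon,\tau/2}-h^{\varepsilon,\tau}\big\|_2\le CT\tau^{1/10}$.*

*Proof.* Part (i): Removing disorder amounts to taking a conditional expectation, which decreases $\Lambda_k$. So we may assume that the disorder is on throughout $[n+\tau,n+1-\tau]$. By (I),
$$p_1(0)^k\,\mathbb E[\kappa_{n,n+1}^k]\longrightarrow\big\|\mathcal Q_{1/2-\tau}\,p_\tau^{\otimes k}\big\|_{L^2}^2.$$
Lemma 6.1 bounds the positive moments, and (6.2) then bounds the negative ones.

Part (ii): Halve the $O(T)$ gaps one at a time. Let $\kappa$ and $\kappa^+$ denote $\kappa_{n-1,n+1}$ before and after the gap at $n$ is halved. By shear invariance, their joint law does not depend on the endpoints.

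Since $\kappa$ is a conditional expectation of $\kappa^+$,
$$\|\kappa^+-\kappa\|_2^2=\mathbb E[(\kappa^+)^2]-\mathbb E[\kappa^2]=\mathrm E\big[e^{A}(e^{A'}-1)\big].$$
Here $A$ and $A'$ are the integrals of $\beta^2V(B_s-B_s')$, for two independent bridges, over the old and the newly added disorder times. As $V\ge0$, this expression is largest when the outer gaps have half-width $\tau/2$ and no other disorder is missing.

Put $v:=\mathcal Q_{1-3\tau/2}\,p_{\tau/2}^{\otimes2}$. By (I),
$$\limsup_{\varepsilon\to0}\|\kappa^+-\kappa\|_2^2\le C\big\langle v,(\mathcal Q_{\tau/2}P_\tau\mathcal Q_{\tau/2}-P_{2\tau})v\big\rangle\le C\big\langle v,(e^{E\tau}-P_{2\tau})v\big\rangle\le C\sqrt\tau\,\|v\|_{H^{1/2}}^2.$$

The change in the free energy is $\log(\zeta^+/\zeta)$, where $\zeta^+$ and $\zeta$ are averages of $\kappa^+$ and $\kappa$ against the same independent probability measure. We have
$$\log^2(\zeta^+/\zeta)\le|\zeta^+-\zeta|\,\big(1/\zeta+1/\zeta^+\big).$$
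By Cauchy–Schwarz, Remark 3.1, Lemma 6.1, and part (i), the upper limit of its mean is at most $C\tau^{1/4}(\log\frac1\tau)^C\le C\tau^{1/5}$. Take square roots and sum over the gaps. ∎

### 6.3 Conclusion

Dilating time by $L$ only changes $\vartheta$, so we may assume that $L\le\varsigma\le T$.

Take $\tau=T^{-10}$. By Lemma 6.2(i), the hypotheses of Proposition 5.1 hold with $2T$ in place of $T$, for any choice of $\varsigma(T)$ and any $\varepsilon(T)$ that vanishes quickly enough. Thus, uniformly in $\varsigma$,
$$\limsup_{\varepsilon\to0}\operatorname{Var}(h^{\varepsilon,\tau})\le T^{2/3+o(1)}.$$
Summing Lemma 6.2(ii) over $\tau_j:=2^{-j}\tau$ changes the standard deviation by at most a constant. Hence
$$\sup_{j\ge0}\,\limsup_{\varepsilon\to0}\operatorname{Var}(h^{\varepsilon,\tau_j})\le T^{2/3+o(1)}.\tag{6.4}$$
By Lemma 5.2, the mean square displacements of these polymers at time $\varsigma+T$ obey the corresponding bound $T^{4/3+o(1)}$.

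Now fix $T$ and $\varsigma$. Let $\nu^{\varepsilon,\tau}(dy):=Z_{0,\varsigma+T}(0,y)\,dy$ be the unnormalized endpoint measure. All of these measures have mean $p_{\varsigma+T}(y)dy$, which controls their tails. By Section 2.2, $\nu^{\varepsilon,0}$ converges weakly in law to $\nu^\vartheta_{\varsigma,T}$.

For $\varphi\in C_c(\mathbb R^2)$, statement (I) gives
$$\lim_{\varepsilon\to0}\big\|\nu^{\varepsilon,0}(\varphi)-\nu^{\varepsilon,\tau_j}(\varphi)\big\|_2^2=\big\langle p_\varsigma^{\otimes2},(\mathcal Q_T-\Pi_j)\varphi^{\otimes2}\big\rangle.$$
Here $\Pi_j$ is an alternating product of a bounded number of factors $\mathcal Q_t$ and $P_t$. The total time in the factors $P_t$ vanishes as $j\to\infty$, so $\Pi_j\to\mathcal Q_T$ strongly. Therefore, if $\varepsilon_j\to0$ quickly enough, $\nu^{\varepsilon_j,\tau_j}$ converges weakly in law to $\nu^\vartheta_{\varsigma,T}$.

Write the variance in (6.4) as half the mean square difference of two independent copies, and apply Fatou's lemma. This shows first that the limiting mass, which has mean one, is a.s. positive. It then gives the variance bound of Theorem 2.4. The second moment of a probability measure is lower semicontinuous under weak convergence, so Fatou's lemma also gives the displacement bound. ∎
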